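\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}

\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Exponential mixing for Reeb flows]{Exponential mixing of measures of maximal entropy for three-dimensional Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every ergodic measure of maximal entropy of a $C^\infty$ Reeb flow with positive entropy on a closed $3$-manifold is exponentially mixing. No hyperbolicity is assumed. In particular, Knieper's measure mixes exponentially on every closed nonpositively curved surface of genus at least two. The result extends to H\"older potentials with no equilibrium state of zero entropy. The proof uses the absence of entropy along neutral orbit segments to build a tower with exponential tails, and the contact form to obtain cancellation on that tower.
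\end{abstract}

\maketitle

\section{Introduction}

Let $\ph=(\ph^t)$ be a flow on a closed manifold $M$, and write $h(\nu)$ for the entropy of its time-one map with respect to an invariant probability $\nu$. The \emph{pressure} of a continuous function $\psi$ is
$$
P(\psi)=\sup_\nu\Big\{h(\nu)+\int\psi\,d\nu\Big\}.
$$
The maximizing measures are the \emph{equilibrium states} of $\psi$. For $\psi=0$ the pressure is the topological entropy, and they are called \emph{measures of maximal entropy} (MME). They exist whenever the flow is $C^\infty$ \cite{Ne}.

This paper is about their speed of mixing. A measure $\mu$ is \emph{exponentially mixing} if for each $\beta\in(0,1]$ there are $K,c>0$ such that
$$
\Big|\int f\cdot (g\circ\ph^t)\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le Ke^{-ct}\|f\|_{C^\beta}\|g\|_{C^\beta}
$$
for all $\beta$-H\"older $f,g$ and all $t\ge0$.

For geodesic flows on negatively curved surfaces, exponential mixing of equilibrium states is a theorem of Dolgopyat \cite{Do}. It was extended to other Anosov flows by Liverani \cite{Li}, Stoyanov \cite{St} and Tsujii--Zhang \cite{TZ}, among others. If the curvature is only nonpositive and the genus is at least two, the MME is still unique by Knieper \cite{Kn} and mixing by Babillot \cite{Ba}. Climenhaga, Knieper and War proved uniqueness for surfaces without conjugate points \cite{CKW}. To our knowledge, it has remained open whether these measures mix exponentially when the flow is not Anosov. We show that they do.

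\begin{theo}\label{t.surface}
Consider a $C^\infty$ Riemannian metric on a closed surface of genus at least two. If it has nonpositive curvature, or more generally no conjugate points, then the MME of its geodesic flow is exponentially mixing.
\end{theo}

By contrast, the rates obtained in \cite{LMM} for the Liouville measure of certain nonpositively curved surfaces are polynomial.

The curvature plays no role in the proof. A \emph{contact form} on a $3$-manifold is a $1$-form $\alpha$ such that $\alpha\wedge d\alpha$ never vanishes. Its \emph{Reeb flow} is generated by the vector field $X$ with $\alpha(X)=1$ and $d\alpha(X,\cdot)=0$. Geodesic flows of surfaces are of this kind.

\begin{theo}\label{t.reeb}
Let $\ph$ be the Reeb flow of a $C^\infty$ contact form on a closed $3$-manifold. If its topological entropy is positive, then every ergodic MME is exponentially mixing.
\end{theo}

This applies to every $C^\infty$ metric on a surface of genus at least two, since the entropy is then positive \cite{Di}. Thus it contains Theorem~\ref{t.surface}. The measures in Theorem~\ref{t.reeb} were known to be Bernoulli, by Ledrappier--Lima--Sarig \cite{LLS}, and finite in number, by Zang \cite{Za}.

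\begin{defn}
A continuous function $\psi$ has a \emph{gap} if $P(\psi)>\sup_\nu\int\psi\,d\nu$. Equivalently, no equilibrium state of $\psi$ has zero entropy.
\end{defn}

Theorem~\ref{t.reeb} is the case $\psi=0$ of the following result.

\begin{ltheorem}\label{t.A}
Let $\ph$ be the Reeb flow of a $C^\infty$ contact form on a closed $3$-manifold $M$, and let $\psi$ be a H\"older function with a gap. Then every ergodic equilibrium state $\mu$ of $\psi$ is exponentially mixing.
\end{ltheorem}

The proof passes through a tower in the sense of Young \cite{Yg}. We write $\sigma$ for the shift.

\begin{ltheorem}\label{t.B}
In the setting of Theorem~\ref{t.A} there are a countable set $\cA$, a Gibbs measure $m$ on $\cA^{\mathbb Z}$, a locally H\"older function $\tau\colon\cA^{\mathbb Z}\to[1,\infty)$ and a H\"older map $\pi\colon\cA^{\mathbb Z}\to M$ such that:
\begin{enumerate}
\item $\ph^{\tau(\omega)}\pi(\omega)=\pi(\sigma\omega)$;
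\item $\mu$ is the image of the normalized suspension of $m$ under $(\omega,t)\mapsto\ph^t\pi(\omega)$;
\item $\int e^{\delta\tau}dm<\infty$ for some $\delta>0$.
\end{enumerate}
\end{ltheorem}

Item (3) is a form of the strong positive recurrence of Buzzi, Crovisier and Sarig \cite{BCS2}. It rests on their discovery \cite{BCS1} that \emph{neutral blocks}, the stretches of an orbit along which a curve is not expanded, produce no entropy. Marin, Poletti and Veiga \cite{MPV} showed that this mechanism survives when the surface is only a fiber of a larger system, and deduced exponential mixing for skew products from an entropy gap. We follow their scheme, with the contact planes in place of the fibers. The resulting statement is Theorem~\ref{t.C} in the next section. Related results appear in \cite{Za,BLY} for flows, in \cite{LY} for potentials and in \cite{BLT} in higher dimension. We need a weighted, finite-time version, so we include a proof, based on Burguet's reparametrizations \cite{Bu}.

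For a diffeomorphism, exponential tails give exponential mixing up to a period. For a flow they do not, even in the uniformly hyperbolic case \cite{Po}. Two parts of the argument deal with this. In Section~\ref{s.returns} we build the tower inside one small section, where the temporal distance is an area. In Section~\ref{s.cancel} we prove a cancellation estimate that needs neither a smooth stable foliation nor a doubling measure.

\section{Preliminaries and statement of Theorem \ref{t.C}}

From now on $\ph$ and $\psi$ are as in Theorem~\ref{t.A}. We subtract a constant from $\psi$ so that
$$
P(\psi)=0,\qquad \sup_\nu\int\psi\,d\nu=-h_0<0,
$$
and we write $\psi_T(z)=\int_0^T\psi(\ph^tz)\,dt$. The letters $K,c$ denote positive constants whose values may change.

\subsection{The projective bundle}
The flow preserves the plane field $\xi=\ker\alpha$ and the form $d\alpha$. Choose a Riemannian metric for which $d\alpha$ is the area form of $\xi$, and $\Lambda$ such that $\|D\ph^t\|\le e^{\Lambda|t|}$. Let $\wh M$ be the bundle of lines in $\xi$, with the induced flow $\wh\ph$. For $\ell\in\wh M$ put
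$$
a_\ell(t)=\log\|D\ph^t|_\ell\|.
$$

Let $\nu$ be an equilibrium state. Almost all its ergodic components are equilibrium states, so they have entropy at least $h_0$. By Ruelle's inequality, $\nu$-a.e.\ point has an Oseledets splitting $\xi=E^u\oplus E^s$, with opposite exponents of modulus at least $h_0$. The \emph{unstable lift} $\wh\nu$ is the image of $\nu$ under $z\mapsto E^u(z)$. It is the only invariant lift for which $\lim a_\ell(t)/t>0$ almost everywhere.

\subsection{Homoclinic relation}
Two hyperbolic ergodic measures are \emph{homoclinically related} if there are sets of positive measure, one for each, such that the unstable manifold of the orbit of any point in either set has a transverse intersection with the stable manifold of the orbit of any point in the other. This is an equivalence relation. The irreducible coding of homoclinic classes by Buzzi--Crovisier--Lima, together with the uniqueness theorem of Buzzi--Sarig for Markov shifts, gives the following.

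\begin{theo}[\cite{BCL,BS}]\label{t.BCL}
For a $C^2$ flow without fixed points on a closed $3$-manifold, two homoclinically related hyperbolic ergodic equilibrium states of a H\"older function are equal.
\end{theo}

\subsection{Pesin blocks}
Fix
$$
\chi=h_0/2,\qquad\chi_1=h_0/3,\qquad\gamma=h_0/16,\qquad\eps=h_0/1000.
$$
Let $\Pi(C)$ be the compact set of lines $\ell$ such that
\begin{equation}\label{e.Pi}
a_\ell(t')-a_\ell(t)\ge\chi(t'-t)-\eps\max(|t|,|t'|)-C\quad\text{for all }t\le t'.
\end{equation}
The union of these sets has full measure for the unstable lift of any equilibrium state.

\begin{lemma}\label{l.pliss}
Let $\wh\nu_k$ be invariant probabilities on $\wh M$ converging to the unstable lift $\wh\nu$ of an equilibrium state. For every open set $O$ and every $C\ge1$,
$$
\liminf_k\wh\nu_k(O\cap\Pi(C))\ge\wh\nu(O\cap\Pi(C-1)).
$$
\end{lemma}

\begin{proof}
The function $f_N(\ell)=(\chi-a_\ell(N)/N)^+$ is continuous, and $\int f_N\,d\wh\nu\to0$ as $N\to\infty$. For every line,
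$$
a_\ell(t')-a_\ell(t)\ge\chi(t'-t)-\int_t^{t'}f_N(\wh\ph^s\ell)\,ds-\Lambda N.
$$
By the maximal ergodic inequality, outside a set of $\wh\nu_k$-measure at most $8\eps^{-1}\int f_N\,d\wh\nu_k$ we have $\int_{-t}^tf_N(\wh\ph^s\ell)\,ds\le\eps t/2$ for all $t>0$. There \eqref{e.Pi} holds whenever $\max(|t|,|t'|)\ge2\Lambda N/\eps$. The remaining inequalities in \eqref{e.Pi} hold on an open neighborhood of $\Pi(C-1)$. Let $k\to\infty$, and then $N\to\infty$.
\end{proof}

\subsection{The counting theorem}
A regular arc is \emph{Legendrian} if it is tangent to $\xi$.

\begin{ltheorem}\label{t.C}
Let $\Gamma$ be a compact $C^\infty$ Legendrian arc, $c>0$ and $T_k\to\infty$. Let $E_k\subset\Gamma$ be finite sets such that the subarc between any two points of $E_k$ is mapped by $\ph^{T_k}$ to an arc of length at least $c$. Then
$$
\Theta:=\limsup_k\frac1{T_k}\log\sum_{z\in E_k}e^{\psi_{T_k}(z)}\le0.
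$$
If $\Theta=0$, there are $z_k\in E_k$ such that, along a subsequence, the measures
\begin{equation}\label{e.emp}
\frac1{T_k}\int_0^{T_k}\delta_{\wh\ph^t(T_{z_k}\Gamma)}\,dt
\end{equation}
converge to the unstable lift of an equilibrium state.
\end{ltheorem}

\section{Reparametrizations and proof of Theorem \ref{t.C}}

Embed $M$ in a Euclidean space. Given $r\ge2$, the \emph{size} of an arc $\varsigma\colon[0,1]\to M$ is $\|\varsigma'\|_\infty$. We call the arc \emph{flat} if $\|\varsigma^{(j)}\|_\infty\le\|\varsigma'\|_\infty/10$ for $2\le j\le r$. The velocity of a flat arc varies by at most a tenth of its size. Subarcs are always reparametrized affinely by $[0,1]$, and cutting a flat arc into equal parts gives flat arcs. The next lemma is Burguet's form \cite{Bu} of Yomdin's estimate \cite{Yo}.

\begin{lemma}\label{l.rep}
For $\eta>0$ there is $r$ such that, for all large $p$, there is $\epsilon_p>0$ with the following property. The image under $\ph^p$ of a flat arc of size at most $\epsilon_p$ can be cut into at most $e^{\eta p}$ flat arcs.
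\end{lemma}

\begin{proof}
Let $s$ be the size of the arc $\varsigma$ and $v=(\ph^p\circ\varsigma)'$. Here constants depend on $r$ but not on $p$. If $\epsilon_p$ is small, the chain rule gives $|v|\ge ce^{-\Lambda p}s$ and $|v^{(j)}|\le Ke^{\Lambda p}s$ for $j\le r-1$.

Cut $[0,1]$ into at most $Ke^{2\Lambda p/(r-1)}$ intervals $J$ with $|J|^{r-1}\|v^{(r-1)}\|_\infty\le\min|v|/100$. On each of them, $v$ is within $|v|/100$ of a polynomial $\tilde v$ of degree at most $r-2$. The function $|\tilde v|^2$ has at most $2r$ intervals of monotonicity. So $J$ can be cut into at most $Kp$ intervals $J'$ on which $|\tilde v|$ varies by a factor of at most $2$. By the Landau--Kolmogorov inequality,
$$
|J'|^j\sup_{J'}|v^{(j)}|\le K\min_{J'}|v|\qquad(j\le r-1).
$$
Cutting each $J'$ into a bounded number of equal parts gives flat arcs. It suffices to take $2\Lambda/(r-1)<\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
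Cover the space of probabilities on $\wh M$ by finitely many small balls, and keep the points of $E_k$ whose measures \eqref{e.emp} lie in the ball of largest total weight. Let the radius tend slowly to zero and pass to a subsequence. We may thus assume that $\Theta$ is a limit, and that the measures \eqref{e.emp} converge to an invariant measure $\wh\nu$ uniformly in $z_k\in E_k$.

Let $\nu$ be its projection, and let $\beta$ be the $\wh\nu$-measure of the set where $\lim a_\ell(t)/t>0$. It suffices to prove
\begin{equation}\label{e.two}
\Theta\le h(\nu)+\int\psi\,d\nu\qquad\text{and}\qquad\Theta\le-(1-\beta)h_0.
\end{equation}

Fix $\eta>0$ and a large $p$. Cut $\Gamma$ into flat arcs of size at most $\epsilon_p$. To define the \emph{children} of such an arc, apply Lemma~\ref{l.rep}, and cut each resulting arc, of size $s$ say, into $\lceil s/\epsilon_p\rceil$ equal parts. We record two facts.
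\begin{itemize}
\item[(i)] At most $Ke^{\eta p}\le e^{2\eta p}$ children meet a given set of diameter $\epsilon_p$.
\item[(ii)] We have $\lceil s/\epsilon_p\rceil\le Ke^{a_\ell(p)^+}$, where $\ell$ is any tangent line to the preimage of the arc being cut.
\end{itemize}
Moreover, an arc of generation $T_k/p+O(1)$ contains the images of boundedly many points of $E_k$.

By (i), a Bowen ball of radius $\epsilon_p/2$ and length $T_k$ contains at most $Ke^{2\eta T_k}$ points of $E_k$. Selecting points in order of decreasing weight, we obtain a $(T_k,\epsilon_p/2)$-separated subset that carries at least a fraction $ce^{-2\eta T_k}$ of the weight. The proof of the variational principle \cite[Theorem 9.10]{Wa} gives $\Theta-2\eta\le h(\nu)+\int\psi\,d\nu$. This proves the first inequality.

For the second one, use the ergodic theorem to choose $p$ so that the integral of $a_\ell(p)^+$ over $\{\lim a_\ell(t)/t\le0\}$ is at most $\eta^2p$. Let $L=qp$ with $q$ large. By Markov's inequality, the open set
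$$
\mathcal N=\Big\{\ell:\sum_{j<q}a_{\wh\ph^{jp}\ell}(p)^+<\eta L\Big\}
$$
has $\wh\nu$-measure at least $1-\beta-\eta$. For large $q$ we also have $\sup\psi_L\le(-h_0+\eta)L$. Since $P(\psi)=0$, we can cover $M$ by sets $D_i$ whose images up to time $L$ have diameter at most $\epsilon_p$, with $\sum_i\sup_{D_i}e^{\psi_L}\le e^{\eta L}$.

Divide time into blocks of length $L$, starting from some $t_0\in[0,L)$. A block is \emph{neutral} for $z\in E_k$ if the image of $T_z\Gamma$ at the start of the block is in $\mathcal N$. Averaging over $t_0$, we find for large $k$ a value of $t_0$ for which points carrying a fraction $\eta$ of the weight have a proportion at least $1-\beta-3\eta$ of neutral blocks. Start the generations from $\ph^{t_0}\Gamma$, and fix the list of neutral blocks. There are at most $2^{T_k/L}$ lists.

Consider an arc at the start of a block. Choose one of its descendants $q$ generations later by making each successive choice uniformly at random. By (ii), a descendant that contains the image of a point with tangent line in $\mathcal N$ is reached with probability at least $e^{-3\eta L}$. So there are at most $e^{3\eta L}$ such descendants, and a neutral block multiplies the weighted count by at most $e^{(4\eta-h_0)L}$. In any other block, (i) gives at most $e^{2\eta L}$ descendants for each $D_i$, so the factor is at most $e^{3\eta L}$. Hence
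$$
\Theta\le\frac{\log2}L+4\eta-(1-\beta-3\eta)h_0,
$$
and \eqref{e.two} follows.
\end{proof}

\section{Hyperbolic returns}\label{s.returns}

The construction in this section depends on a number $C\ge3$ and on a \emph{center} $z_*$. The center is a nonperiodic Oseledets regular point with nonzero exponents in $\xi$. Put $C_1=2C+2$.

\subsection{Branches}
Choose Darboux coordinates at $z_*$ with $\alpha=dt+y\,dx$, such that $E^u(z_*)$ and $E^s(z_*)$ are the directions of $x$ and $y$. Consider the box
$$
Q=\{t=0,\ |x|\le\rho,\ |y|\le\rho\}.
$$
Its minimal return time $T_{\min}$ tends to infinity as $\rho\to0$. We identify $T_zQ$ with $\xi_z$ by projecting along $X$. A line is \emph{horizontal} if $|dy|\le\kappa|dx|$ on it, and \emph{vertical} if $|dx|\le\kappa|dy|$. We choose $\kappa<1/10$ small, and then $\rho$ small.

A \emph{segment} is a pair $(\ell,T)$, where $\ell$ is a horizontal line at a point $z\in Q$, $T>0$ and $\ph^Tz\in Q$. It belongs to the connected component of $(z,T)$ in the set $\{(z,t)\in Q\times(0,\infty):\ph^tz\in Q\}$. We write $d(t)=\min(t,T-t)$. We use two conditions on a segment, each required for all $0\le t\le t'\le T$:
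\begin{align*}
H^+(\chi',C'):&\quad a_\ell(t')-a_\ell(t)\ge\chi'(t'-t)-\eps t'-C',\\
H^-(\chi',C'):&\quad a_\ell(t')-a_\ell(t)\ge\chi'(t'-t)-\eps(T-t)-C'.
\end{align*}
The first passes to initial parts of a segment, and the second to final parts. A segment starting in $\Pi(C)$ satisfies $H^+(\chi,C)$. One ending in $\Pi(C)$ satisfies $H^-(\chi,C)$.

The next lemma is a finite-time form of the estimates behind Katok's closing lemma \cite{Ka}.

\begin{lemma}\label{l.branch}
Suppose a segment satisfies both $H^\pm(\chi_1,C_1+1)$, starts in $\{|x|\le3\rho/4\}$ and ends in $\{|y|\le3\rho/4\}$. Then its component has the following properties.
\begin{itemize}
\item[(a)] Its pairs of endpoints $(x,y),(x',y')$ form the graph of a smooth map $(y,x')\mapsto(x,y')$ on $[-\rho,\rho]^2$, with partial derivatives of modulus at most $\kappa/10$.
\item[(b)] Any two of its segments $(\ell,T),(\ell',T')$ satisfy $|T-T'|\le K\rho$ and $|a_\ell-a_{\ell'}|\le1/4$ on $[0,T]$. If one satisfies $H^+(\chi',C')$ or $H^-(\chi',C')$ with $0<\chi'\le\chi$, the other satisfies it with $C'+1$.
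\item[(c)] For any two of its segments there is $s$, with $|s|\le K\rho$, such that
$$
\dist(\wh\ph^t\ell,\wh\ph^{t+s}\ell')\le Ke^{-\gamma d(t)}\qquad(0\le t\le T).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Constants here do not depend on $\kappa,\rho,T$, and $o(1)$ refers to $\rho\to0$. Let $(\ell,T)$ be the given segment, based at $z$. Take times $0=t_0<\dots<t_n=T$ with gaps in $[1/2,1]$, and put $d_j=d(t_j)$ and $z_j=\ph^{t_j}z$. Let $u_j\in\xi_{z_j}$ be the images of a vector spanning $\ell$. Let $s_j$ be the preimages of the vector $\partial_y$ at $z_n$.

By $H^-$, the vector $u_n$ is contracted backwards at a uniform rate for time $T\ge T_{\min}$. The only line at $z_*$ contracted for all negative times is $E^u(z_*)$. So the direction of $u_n$ is $o(1)$-close to that of $\partial_x$.

The two conditions give $|u_i|/|u_j|\le Ke^{-(\chi_1-\eps)(t_j-t_i)+\eps d_i}$ for $i\le j$. In orthonormal frames whose first vector is along $u_j$, the one-step derivatives are bounded triangular matrices of determinant one. It follows that
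$$
|\cot\angle(u_i,s_i)|\le K\sum_{j\ge i}\frac{|u_i|^2}{|u_j|^2}\le Ke^{2\eps d_i}.
$$
Since $|u_j||s_j|\sin\angle(u_j,s_j)$ is constant,
\begin{equation}\label{e.hyp}
\frac{|u_i|}{|u_j|}+\frac{|s_j|}{|s_i|}\le Ke^{-4\gamma(t_j-t_i)+3\eps\min(d_i,d_j)}\qquad(i\le j).
\end{equation}
In particular, the direction of $s_0$ is $o(1)$-close to that of $\partial_y$.

Take uniformly smooth sections through the points $z_j$, the first and last lying in $\{t=0\}$. In charts modelled on $\xi_{z_j}$, the Poincar\'e maps are $A_j+R_j$, with $A_j$ linear, $R_j(0)=0$ and $\|DR_j(v)\|\le K|v|$. Let $A_{i,j}$ be the linear transport from $z_j$ to $z_i$, and let $P^u,P^s$ be the projections of the splitting. Orbits $(v_i)$ with prescribed $P^sv_0$ and $P^uv_n$ are the solutions of
\begin{align*}
v_i={}&A_{i,0}P^sv_0+A_{i,n}P^uv_n\\
&+\sum_{j<i}A_{i,j+1}P^sR_j(v_j)-\sum_{i\le j<n}A_{i,j+1}P^uR_j(v_j).
\end{align*}
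Take boundary data of size $O(\rho)$, and use the norm $\max_j|v_j|e^{3\gamma d_j}$. By \eqref{e.hyp} and the angle bound, the right side maps a ball of radius $O(\rho)$ to itself, with Lipschitz constant $O(\rho)$. So there is a solution with $|v_j|\le K\rho e^{-3\gamma d_j}$. It is smooth in the data, and its derivative is within $O(\rho)$ of that of the linear solution.

The resulting surface of pairs of endpoints has tangent planes $o(1)$-close to $\mathbb R\partial_y\times\mathbb R\partial_x$. Its part over $[-\rho,\rho]^2$ is therefore a graph as in (a). On this graph $|x|,|y'|<\rho$, so it is the whole component.

Along a solution, use the unit frames given by $u_j,s_j$. The derivatives differ from the diagonal matrices $A_j$ by $O(\rho e^{-(3\gamma-2\eps)d_j})$. By \eqref{e.hyp} and induction on $j$, the image of a horizontal line has slope at most $K(\kappa+\rho)e^{-2\gamma d_j}$ in these frames. Its logarithmic expansion therefore differs from that of $\ell$ by $O(\kappa+\rho)$. The time of flight at step $j$ is $t_{j+1}-t_j+O(|v_j|)$. These estimates give (b). They also give (c), where $s$ is the time difference accumulated at the middle step.
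\end{proof}

We call these components, and their products as defined next, \emph{branches}. A branch $w$ defines a map $F_w=\ph^{\tau_w}$ from a vertical strip $V_w$ crossing $Q$ onto a horizontal strip crossing $Q$. By (a), $F_w$ preserves and expands horizontal lines, and $F_w^{-1}$ does the same to vertical lines. The \emph{product} $vw$ is the component given by $F_w\circ F_v$ on $F_v^{-1}V_w$. It is again a graph over $[-\rho,\rho]^2$, because the intermediate point solves a contracting equation and lies in the interior of $Q$. Every segment of $vw$ splits into a segment of $v$ and a segment of $w$.

\subsection{Unique factorization}
Conditions $H^\pm$ lose a constant when we change the segment within a branch. The next definition keeps these losses from accumulating.

\begin{defn}
A branch is \emph{regular} if it has a segment that satisfies both $H^\pm(\chi_1,C_1)$, starts in $\{|x|\le\rho/2\}$ and ends in $\{|y|\le\rho/2\}$. A regular branch is
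\begin{itemize}
\item \emph{initial} if some segment satisfies $H^+(\chi,C)$ and starts in $\{|x|\le\rho/4\}$;
\item \emph{terminal} if some segment satisfies $H^-(\chi,C)$ and ends in $\{|y|\le\rho/4\}$.
\end{itemize}
Let $\cW$ be the semigroup of branches that can be written both as a product of initial branches and as a product of terminal branches.
\end{defn}

\begin{lemma}\label{l.prod}
Every segment of a product of initial branches satisfies $H^+(\chi_1,C_1)$ and starts in $\{|x|\le\rho/2\}$. Every segment of a product of terminal branches satisfies $H^-(\chi_1,C_1)$ and ends in $\{|y|\le\rho/2\}$. In particular, all elements of $\cW$ are regular.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.branch}(b), each initial factor satisfies $H^+(\chi,C+1)$. An interval $[t,t']$ overlaps at most $2+(t'-t)/T_{\min}$ factors. Add their inequalities. The terms containing $\eps$ total at most $\eps t'$, and $(C+1)/T_{\min}\le\chi-\chi_1$ for small $\rho$. This gives $H^+(\chi_1,C_1)$. The position follows from Lemma~\ref{l.branch}(a). Terminal factors are treated in the same way.
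\end{proof}

Once a segment is fixed, we write $[t,t']$ for the component of its part between two visits to $Q$.

\begin{lemma}\label{l.cut}
Let $(\ell,T)$ be a segment of an element of $\cW$, and let $0<t<T$. Suppose that $\wh\ph^t\ell$ is a horizontal line at a point of $\frac12Q$. Suppose also that the part before $t$ satisfies $H^-(\chi_1,C_1)$, and the part after $t$ satisfies $H^+(\chi_1,C_1)$. Then $[0,t]$ is a product of initial branches, and $[t,T]$ is a product of terminal branches.
\end{lemma}

\begin{proof}
Write $[0,T]$ as a product of initial branches. We may assume that $t$ lies inside a factor $[t_1,t_2]$. By Lemma~\ref{l.prod} and the hypothesis, $[t_1,t]$ is regular.

Since $[t_1,t_2]$ is regular, the part from $t$ to $t_2$ satisfies $H^-(\chi_1,C_1+1)$ and ends in $\{|y|\le3\rho/4\}$. By Lemma~\ref{l.branch} it determines a branch, and $[t_1,t_2]=[t_1,t]\,[t,t_2]$. Take a segment showing that $[t_1,t_2]$ is initial. Its first part shows that $[t_1,t]$ is initial.

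This proves the first assertion. The second follows in the same way from a factorization into terminal branches.
\end{proof}

Let $\cA$ be the countable set of elements of $\cW$ that are not products of two elements of $\cW$. We call them \emph{letters}. The following argument is the overlap criterion for free semigroups. Climenhaga \cite{Cl} used a criterion of this kind to build towers for subshifts.

\begin{prop}\label{p.free}
Every element of $\cW$ is a product of letters in exactly one way.
\end{prop}

\begin{proof}
Factorizations exist because return times are bounded below. Take two of them, and mark the junction times of both along one segment $(\ell,T)$. For each marked time $t$, both $[0,t]$ and $[t,T]$ are in $\cW$. So the hypotheses of Lemma~\ref{l.cut} hold at $t$, by Lemma~\ref{l.prod}.

If $t<t'$ are marked, apply Lemma~\ref{l.cut} to $[t,T]$ at $t'$, and to $[0,t']$ at $t$. It gives $[t,t']\in\cW$. Hence no junction of one factorization lies inside a letter of the other.
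\end{proof}

\subsection{Coding}
The \emph{central segment} of $w\in\cW$ is the one with $y=x'=0$ and initial direction $\partial_x$. Let $z_w$ be its starting point, $T_w$ its duration, and $\lambda_w$ the inverse of its total expansion. Put $\lambda_\emptyset=1$. Lemma~\ref{l.branch} applies to words of any length, so
\begin{equation}\label{e.lambda}
K^{-1}\le\frac{\lambda_{vw}}{\lambda_v\lambda_w}\le K,\qquad\lambda_w\ge e^{-\Lambda T_w}.
\end{equation}
Also, $F_w$ expands horizontal lines by a factor comparable to $\lambda_w^{-1}$. For small $\rho$, adding a letter at either end of $w$ divides $\lambda_w$ by at least $2$.

For $\zeta\in\cA^{\mathbb N}$, the strips $V_{\zeta_0\dots\zeta_n}$ shrink to a vertical Lipschitz graph $W(\zeta)$ crossing $Q$. Similarly, a past determines a horizontal graph. For $\omega\in\cA^{\mathbb Z}$, with future $\omega^+$, let $\pi(\omega)$ be the intersection of the two graphs. Put
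$$
\tau(\omega)=\tau_{\omega_0}(\pi(\omega)),\qquad\Psi(\omega)=\psi_{\tau(\omega)}(\pi(\omega)).
$$
Then $\ph^\tau\pi=\pi\sigma$. Apply Lemma~\ref{l.branch}(c) to the word $\omega_{-n}\dots\omega_n$. It gives $\theta\in[1/2,1)$ such that, if $\omega,\omega'$ agree on $[-n,n]$ with $n\ge0$, then
\begin{equation}\label{e.holder}
|\tau(\omega)-\tau(\omega')|+|\Psi(\omega)-\Psi(\omega')|+\dist(\ph^t\pi\omega,\ph^t\pi\omega')\le K\theta^n
\end{equation}
for $-1\le t\le\tau(\omega)+1$. It also shows that the integrals of $\psi$ along two segments of the same word differ by at most $K$.

Call an ergodic measure \emph{coded} if it is the image of an invariant probability of the suspension flow with roof $\tau$. Coded measures are hyperbolic by Lemma~\ref{l.prod}. By Lemma~\ref{l.branch}(c), the two graphs through $\pi(\omega)$ lie in the stable and unstable manifolds of its orbit. Thus \emph{any two coded measures are homoclinically related}.

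Let $O$ be a small open neighborhood of $E^u(z_*)$ in $\wh M$. Every line in $O\cap\Pi(C-1)$ is taken, in a time of modulus at most one, into
$$
R=\{\text{horizontal lines over }\tfrac14Q\}\cap\Pi(C).
$$

\begin{lemma}\label{l.lift}
Let $\nu$ be a hyperbolic ergodic measure whose unstable lift gives positive measure to $O\cap\Pi(C-1)$. Then $\nu$ is coded, by a measure isomorphic to it.
\end{lemma}

\begin{proof}
Almost every lifted orbit visits $R$ infinitely often in both directions of time. The segment between consecutive visits determines a branch that is both initial and terminal, hence in $\cW$. Factoring these branches into letters gives a measurable equivariant map to the suspension. It is a right inverse of $(\omega,t)\mapsto\ph^t\pi(\omega)$.
\end{proof}

\section{Proof of Theorem \ref{t.B}}

Choose $C$ with $\wh\mu(\Pi(C-2))>0$. Choose a center $z_*$ such that $E^u(z_*)$ is in the support of the restriction of $\wh\mu$ to $\Pi(C-2)$. Then $\mu$ is coded, by Lemma~\ref{l.lift}. For $\mathcal E\subset\cW$ put
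$$
Z_k(\mathcal E)=\sum_{w\in\mathcal E,\ k\le T_w<k+1}e^{\psi_k(z_w)}.
$$

\begin{prop}\label{p.gap}
We have $\limsup\frac1k\log Z_k(\cW)\le0$ and $\limsup\frac1k\log Z_k(\cA)<0$.
\end{prop}

\begin{proof}
Distinct words whose durations differ by at most one have disjoint vertical strips, since $T_{\min}$ is large. The points $z_w$ lie on the Legendrian arc $\Gamma=Q\cap\{y=0\}$. Each half of $\Gamma\cap V_w$ is mapped by $F_w$ to an arc of length at least $\rho$. So Theorem~\ref{t.C} applies, and gives the first inequality.

Suppose the second one fails. Theorem~\ref{t.C} gives letters $a_k$, with $T_{a_k}\to\infty$, whose central segments equidistribute towards the unstable lift $\wh\nu$ of an equilibrium state $\nu$. Let $\nu_k$ be the measure on the closed orbit coded by $\dots a_ka_ka_k\dots$. By Lemma~\ref{l.branch}(c), the unstable lifts $\wh\nu_k$ also converge to $\wh\nu$.

We claim that $\nu\ge c\mu$ for some $c>0$. Choose a constant $C'$ and a center for $\nu$ as we did for $\mu$. Section~\ref{s.returns} gives a second coding and an open set $O'$ with $\wh\nu(O'\cap\Pi(C'-2))>0$. By Lemmas~\ref{l.pliss} and~\ref{l.lift}, this second coding codes $\nu_k$ for large $k$. It also codes a set of ergodic components of $\nu$ of positive weight. These components are homoclinically related to $\nu_k$, which is related to $\mu$ through the first coding. Almost all of them equal $\mu$, by Theorem~\ref{t.BCL}. This proves the claim.

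It follows that $\wh\nu(O\cap\Pi(C-2))>0$. By Lemma~\ref{l.pliss}, the measures $\wh\nu_k(O\cap\Pi(C-1))$ are bounded below for large $k$. So the periodic segment $(\ell,T)$ of $a_k$ visits $R$ at some time $t\in(0,T)$.

By Lemma~\ref{l.prod} and the definition of $R$, the branch $[0,t]$ is terminal and the branch $[t,T]$ is initial. Lemma~\ref{l.cut} now shows that both are in $\cW$. This is impossible, since $a_k$ is a letter.
\end{proof}

We use the thermodynamic formalism of countable full shifts \cite[Chapter 2]{MU}, after the usual reduction to one-sided potentials. Let $\Psi$ satisfy \eqref{e.holder} and $\sum_a\sup_{[a]}e^\Psi<\infty$. If it has an equilibrium state for which $\Psi$ is integrable, this state is its unique invariant Gibbs measure $m$. On one-sided sequences, $m$ has a normalized transfer operator
$$
\cL_0f(\zeta)=\sum_aG(a\zeta)f(a\zeta),\qquad\cL_01=1.
$$
Write $G_n=\prod_{j<n}G\circ\sigma^j$, and let $n(\zeta,\zeta')$ be the length of the longest common prefix. After increasing $\theta$ we have, for words $w$ of any length $n$,
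\begin{equation}\label{e.gibbs}
\frac{G_n(w\zeta)}{G_n(w\zeta')}\le\exp\big(K\theta^{n(\zeta,\zeta')}\big),\qquad K^{-1}\le\frac{m[vw]}{m[v]\,m[w]}\le K.
\end{equation}
Moreover, $\cL_0$ has a spectral gap on the Lipschitz functions for the metric $\theta^{n(\zeta,\zeta')}$.

\begin{proof}[Proof of Theorem~\ref{t.B}]
The second inequality of Proposition~\ref{p.gap} gives
$$
\sum_{a\in\cA}\sup_{[a]}e^{\Psi+\delta\tau}<\infty
$$
for some $\delta>0$. So the pressure of $\Psi-\eta\tau$ is finite and continuous for $\eta$ near zero. By Proposition~\ref{p.free} and the first inequality, it is at most zero for $\eta>0$, hence also for $\eta=0$.

The lift of $\mu$ given by Lemma~\ref{l.lift} is the suspension of a probability $m$ with $\int\tau\,dm<\infty$. By Abramov's formula,
$$
h_m(\sigma)+\int\Psi\,dm=\Big(h(\mu)+\int\psi\,d\mu\Big)\int\tau\,dm=0.
$$
Thus $m$ is the Gibbs measure of $\Psi$. As $m[a]\le K\sup_{[a]}e^\Psi$, item (3) follows.
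\end{proof}

\section{Temporal distance and cancellation}\label{s.cancel}

Since $h(\mu)>0$, there are two different letters $a,b$. The words $\ba=ab$ and $\bb=ba$ are distinct by Proposition~\ref{p.free}, and their durations differ by $O(\rho)$. So their vertical strips are disjoint, and so are their horizontal strips. We replace $\cA$ by $\cA^2$, which makes $\ba,\bb$ letters. Theorem~\ref{t.B} and \eqref{e.lambda}--\eqref{e.gibbs} remain valid. By the exponential tails,
\begin{equation}\label{e.moment}
\sum_am[a]\,\lambda_a^{-\delta_0}<\infty\quad\text{for some }\delta_0>0.
\end{equation}

\subsection{The roof function}
We use the classical relation between return times and areas for contact flows; see \cite{KB}. Since the flow preserves $\alpha$,
\begin{equation}\label{e.exact}
F_w^*(y\,dx)=y\,dx+d\tau_w.
\end{equation}
Let $p(\zeta)$ be the point of $W(\zeta)$ with $y=0$. Let $u(\omega)$ be the integral of $y\,dx$ along $W(\omega^+)$ from $p(\omega^+)$ to $\pi(\omega)$. Define
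$$
r=\tau+u-u\circ\sigma,\qquad\tilde\pi(\omega)=\ph^{-u(\omega)}\pi(\omega).
$$
By \eqref{e.exact}, $r$ depends only on $\omega^+$. The function $u$ is $O(\rho^2)$, and it varies by $O(2^{-n})$ on sequences that agree on $[-n,n]$. So Theorem~\ref{t.B} and the bounds on the roof and on distances in \eqref{e.holder} hold for $r,\tilde\pi$. In addition,
\begin{equation}\label{e.stable}
\dist(\ph^t\tilde\pi(\omega),\ph^tp(\omega^+))\le Ke^{-\gamma t}\qquad(t\ge0).
\end{equation}
Indeed, Lemma~\ref{l.branch}(c), applied to longer and longer words, gives this estimate for $\ph^s\pi(\omega)$ with some small $s$. This $s$ is the limit of the differences between the return times of $\pi(\omega)$ and $p(\omega^+)$, which equals $-u(\omega)$ by \eqref{e.exact}.

Write $r_n$ for the Birkhoff sums of $r$. For words $w,w'$ of length $n$, the \emph{temporal distance} is
$$
\Delta(w,w';\zeta,\zeta')=r_n(w\zeta)-r_n(w\zeta')-r_n(w'\zeta)+r_n(w'\zeta').
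$$

\begin{lemma}\label{l.area}
Suppose $\zeta,\zeta'$ begin with the word $v'$, and $w,w'$ end with the word $v$. Then
$$
|r_n(w\zeta)-r_n(w\zeta')|\le K\lambda_{v'},\qquad|\Delta|\le K\lambda_{vv'}.
$$
If $w,w'$ end with $\ba v,\bb v$, and $\zeta,\zeta'$ begin with $v'\ba,v'\bb$, then $|\Delta|\ge c\lambda_{vv'}$.
\end{lemma}

\begin{proof}
Let $\Gamma_w=F_w(\Gamma\cap V_w)$, a horizontal graph. The form $y\,dx$ vanishes on $\Gamma$. By \eqref{e.exact}, the difference $r_n(w\zeta)-r_n(w\zeta')$ is, up to sign, the integral of $y\,dx$ around the loop formed by $\Gamma$, $W(\zeta)$, $\Gamma_w$ and $W(\zeta')$. Both vertical graphs lie in $V_{v'}$, which has width at most $K\lambda_{v'}$. This gives the first bound.

Write $w=w_1v$ and $w'=w_1'v$. Then $\Delta=\Delta(w_1,w_1';v\zeta,v\zeta')$, which gives the second bound.

In the last case, $\Gamma_{w_1}$ and $\Gamma_{w_1'}$ lie in the horizontal strips of $\ba$ and $\bb$, so they are at distance at least $c$. A segment of constant height joining $W(v\zeta)$ to $W(v\zeta')$ is mapped by $F_{vv'}$ to an arc joining $V_\ba$ to $V_\bb$. So it has length at least $c\lambda_{vv'}$. The four graphs therefore bound a quadrilateral of area at least $c\lambda_{vv'}$. By Stokes' formula, this area is $|\Delta|$.
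\end{proof}

\subsection{A bilinear estimate}
Fix $\zeta_*\in\cA^{\mathbb N}$. Given a word $v$ and an integer $k$, define a probability on $\cA^k$ by $\mathsf p(w)=G_k(wv\zeta_*)$. Let $\mathsf q$ be the law under $m$ of the sequence that follows $v$, conditioned on the cylinder $[v]$. We read $w$ from right to left, and $\zeta$ from left to right. By \eqref{e.gibbs}, under either measure the conditional probability that the next letter is $a$ is comparable to $m[a]$.

The proof below follows the version of Dolgopyat's method due to Dyatlov and Jin \cite{DJ}. A long letter may jump over many scales, and we control this by large deviations. Li and Pan \cite{LP} use large deviations for a similar purpose in the presence of cusps.

\begin{prop}\label{p.bilinear}
There are $K,\delta>0$ with the following property. If $b\in\mathbb R$, $\Omega:=|b|\lambda_v\ge2$ and $k\ge2\log_2|b|$, then for all measurable $U,V$ bounded by one,
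$$
\Big|\iint U(w)V(\zeta)e^{-ibr_k(wv\zeta)}\,d\mathsf p(w)\,d\mathsf q(\zeta)\Big|\le K\Omega^{-\delta}.
$$
\end{prop}

\begin{proof}
Put $\Phi(w,\zeta)=-br_k(wv\zeta)$. Let $d(w,w')$ and $d(\zeta,\zeta')$ be the values of $\lambda$ on the longest common suffix and the longest common prefix. By Lemma~\ref{l.area}, there is $K_0$ such that
\begin{equation}\label{e.mixed}
|\Phi(w,\zeta)-\Phi(w,\zeta')-\Phi(w',\zeta)+\Phi(w',\zeta')|\le K_0\Omega\,d(w,w')\,d(\zeta,\zeta').
\end{equation}
The reverse inequality holds, with another constant, when the first differing letters are $\ba,\bb$ on both sides.

Let $S_0$ be large. We may assume that $\Omega$ is large in terms of $S_0$. Then we can choose $S\in[S_0,S_0^2]$ and an integer $N$ with $K_0\Omega S^{-2N}=1$.

\emph{Cells.} On either side, a \emph{cell of level} $j\le N$ is a cylinder obtained by reading letters until $\lambda\le S^{-2j}$ for the first time. Its \emph{children} are the cells of level $j+1$ that it contains. It is \emph{active} if $\lambda\ge S^{-2j-1}$. We write $I$ for cells of words $w$, and $J$ for cells of sequences $\zeta$.

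The last letter of an inactive cell satisfies $K/\lambda_a\ge S$. Such a letter ends cells of at most $2\log(K/\lambda_a)/\log S$ levels. Only the first $4N\log S$ letters are involved. Put $Y_a=\log(K/\lambda_a)$ if $K/\lambda_a\ge S$, and $Y_a=0$ otherwise. By \eqref{e.moment}, the conditional expectation of $e^{\delta_0Y_a}$ for the next letter tends to one as $S\to\infty$. By the exponential Markov inequality, for large $S_0$,
\begin{equation}\label{e.inactive}
\mathbb P(\text{more than }N/4\text{ levels are inactive})\le e^{-N}
\end{equation}
under both $\mathsf p$ and $\mathsf q$.

\emph{The induction.} Choose $\zeta_J\in J$ and put
$$
f_J(w)=\frac1{\mathsf q(J)}\int_JV(\zeta)e^{i(\Phi(w,\zeta)-\Phi(w,\zeta_J))}\,d\mathsf q(\zeta).
$$
For $J$ of level $l$ and $I$ of level $N-l$, we construct numbers $A(I,J)>0$ such that, for $w,w'\in I$,
\begin{equation}\label{e.ind}
\begin{gathered}
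|f_J(w)|\le A(I,J),\\
|f_J(w)-f_J(w')|\le4K_0\Omega S^{-2l}d(w,w')A(I,J).
\end{gathered}
\end{equation}
For $l=N$ we take $A=1$, by \eqref{e.mixed}.

Now let $I,J$ have levels $j,l$ with $j+l=N-1$. Let $J'$ range over the children of $J$, with conditional probabilities $q_{J'}$. Then
$$
f_J=\sum q_{J'}Z_{J'},\qquad Z_{J'}(w)=e^{i(\Phi(w,\zeta_{J'})-\Phi(w,\zeta_J))}f_{J'}(w).
$$
Put $\bar A^2=\sum q_{J'}A(I,J')^2$. On $I$ we have $|f_J|\le\bar A$ and
$$
|f_J(w)-f_J(w')|\le(1+4S^{-2})K_0\Omega S^{-2l}d(w,w')\bar A.
$$
Thus, for a child $I'$ of $I$, any number $A(I',J)\ge\max(\bar A/2,\sup_{I'}|f_J|)$ satisfies \eqref{e.ind}.

\emph{The gain.} We claim that there are $c_1,\varkappa\in(0,1/2)$, depending on $S_0$, with the following property. If $I$ and $J$ are active, then $I$ has a child of conditional probability at least $c_1$ on which $|f_J|\le(1-\varkappa)\bar A$.

Extend the word of $I$ by letters $\ba$ until $\lambda\le S^{-2j-1}$. At that moment $\lambda$ is comparable to $S^{-2j-1}$, with constants independent of $S$. Add $\ba$ or $\bb$, and continue with letters $\ba$ until level $j+1$. This gives two children $I_0,I_1$. Define $J_0,J_1$ in the same way. All four have conditional probability at least some $c_1>0$.

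Suppose that $|f_J(w_i)|>(1-\varkappa)\bar A$ at points $w_0\in I_0$ and $w_1\in I_1$. At both points,
$$
\sum q_{J'}|Z_{J'}-f_J|^2+\sum q_{J'}\big(A(I,J')^2-|Z_{J'}|^2\big)=\bar A^2-|f_J|^2\le2\varkappa\bar A^2.
$$
All terms on the left are nonnegative. For $J'=J_0,J_1$ and small $\varkappa$, we get $A(I,J')\le2\bar A$ and
$$
Z_{J'}(w_i)=f_J(w_i)+O\big(\sqrt{\varkappa/c_1}\,\bar A\big).
$$
By \eqref{e.ind}, also $|f_{J'}(w_0)-f_{J'}(w_1)|\le8\bar A/S$.

Let $D$ be the mixed difference of $\Phi$ at $w_0,w_1,\zeta_{J_0},\zeta_{J_1}$. Computing the quotient $Z_{J_0}(w_0)Z_{J_1}(w_1)/\big(Z_{J_1}(w_0)Z_{J_0}(w_1)\big)$ in two ways gives
$$
e^{iD}=1+O\big(\sqrt{\varkappa/c_1}+1/S\big).
$$
But \eqref{e.mixed} and its reverse give $c\le|D|\le1$, with $c$ independent of $S$. This is a contradiction if $S_0$ is large and then $\varkappa$ is small. The claim follows.

When $I,J$ are active, set $A(I',J)=(1-\varkappa)\bar A$ for one child given by the claim. In all other cases set $A(I',J)=\bar A$.

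\emph{Conclusion.} Given $(w,\zeta)$, consider the $N$ pairs of cells containing them, of levels $j$ and $N-1-j$. Let $n'$ be the number of pairs in which both cells are active. Let $n''$ be the number of those in which $w$ lies in the selected child. Unwinding the definition of $A$, we see that the square of the integral in the statement has modulus at most
$$
\iint(1-\varkappa)^{2n''}d\mathsf p\,d\mathsf q.
$$
For fixed $\zeta$, conditioning on the successive cells of $w$ gives
$$
\int(1-\varkappa)^{2n''}(1-c_1\varkappa)^{-n'}d\mathsf p\le1.
$$
By \eqref{e.inactive}, the double integral is at most $2e^{-N}+(1-c_1\varkappa)^{N/2}$. Since $N\ge c\log\Omega$, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{t.A}}

Let $|f|_\theta$ be the Lipschitz constant of $f$ for the metric $\theta^{n(\zeta,\zeta')}$. For $|b|\ge1$ put $\|f\|_b=\|f\|_\infty+|f|_\theta/|b|$. Define $\cL_sf=\cL_0(e^{-sr}f)$.

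By the exponential tails and Lemma~\ref{l.area}, $\cL_s$ is holomorphic in a strip $|\re s|\le a_0$. There $\|\cL_s\|_b\le K$ when $|s-ib|\le a_0$. On the imaginary axis, \eqref{e.gibbs} and Lemma~\ref{l.area} give
\begin{equation}\label{e.LY}
\|\cL_{ib}^nf\|_\infty\le\|f\|_\infty,\qquad|\cL_{ib}^nf|_\theta\le K(1+|b|)\|f\|_\infty+\theta^n|f|_\theta.
\end{equation}

\begin{prop}\label{p.resolvent}
There is $a\in(0,1)$ such that $(1-\cL_s)^{-1}$ is holomorphic near $\{|\re s|\le a\}$, except for a simple pole at $0$. Its norm on Lipschitz functions grows at most polynomially in this strip.
\end{prop}

\begin{proof}
Let $|b|$ be large and $n\ge K_1\log|b|$, with $K_1$ large. Let $\|f\|_b\le1$ and $\|g\|_\infty\le1$. We estimate
$$
\int g\,\cL_{ib}^nf\,dm=\int f\,e^{-ibr_n}\,(g\circ\sigma^n)\,dm.
$$
Write a sequence as $wv\zeta$, where $v$ has length $j=\lfloor\eta\log|b|\rfloor$ and $w$ has length $k=n-j$. If $\eta$ is small, \eqref{e.moment} shows that the words $v$ with $\lambda_v<|b|^{-1/2}$ have total measure at most $K^j|b|^{-\delta_0/2}\le|b|^{-c}$.

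Fix any other $v$. By \eqref{e.gibbs}, the conditional law of $(w,\zeta)$ has density $1+O(\theta^j)$ with respect to $\mathsf p\times\mathsf q$. The function $f$ is within $|b|\theta^k$ of a function of $w$ alone. The factor $g(\zeta)e^{-ibr_j(v\zeta)}$ depends only on $\zeta$. So Proposition~\ref{p.bilinear} gives
$$
\|\cL_{ib}^nf\|_{L^1(m)}\le K|b|^{-c}.
$$

We have $|\cL_{ib}^{2n}f|\le\cL_0^n|\cL_{ib}^nf|$. The spectral gap of $\cL_0$ and \eqref{e.LY} therefore give $\|\cL_{ib}^{2n}f\|_\infty\le K|b|^{-c}$. Using \eqref{e.LY} again, $\|\cL_{ib}^{3n}\|_b\le K|b|^{-c}$.

Take $n=\lceil2K_1\log|b|\rceil$. On the disc $|s-ib|\le a_0$, the subharmonic function $\log\|\cL_s^{3n}\|_b$ is at most $K\log|b|$. On its vertical diameter it is at most $-c\log|b|$. By the two-constants theorem, $\|\cL_s^{3n}\|_b\le1/2$ on a concentric disc whose radius does not depend on $b$. Summing the geometric series bounds $(1-\cL_s)^{-1}$ there by a power of $|b|$.

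It remains to consider bounded $b$. By \eqref{e.LY}, the essential spectral radius of $\cL_{ib}$ is less than one. Suppose $\cL_{ib}f=f$ with $f\ne0$ and $b\ne0$. Then $|f|$ is constant and $e^{-ibr}f=f\circ\sigma$. Hence $e^{ib\Delta(w,w';\zeta,\zeta')}\to1$ uniformly as the length of $w,w'$ tends to infinity. This contradicts Lemma~\ref{l.area}, applied with $v$ empty and with a fixed $v'$ such that $K|b|\lambda_{v'}\le1$.

Finally, the simple eigenvalue $1$ of $\cL_0$ has derivative $-\int r\,dm\ne0$ with respect to $s$. So the pole at $0$ is simple. Compactness gives the strip.
\end{proof}

The passage from the resolvent to correlations follows \cite{Po,Do,AGY}.

\begin{proof}[Proof of Theorem~\ref{t.A}]
Let $f,g$ be $C^\infty$, with $\int f\,d\mu=0$. We regard $f$ as a function on the suspension with roof $r$, through $(\omega,t)\mapsto\ph^t\tilde\pi(\omega)$. Let $\tilde g$ be any bounded measurable function of $(\omega^+,t)$. Let $\mathcal C(t)$ be the integral of $f$ times the composition of $\tilde g$ with the suspension flow at time $t$.

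Let $\bar f(\zeta,t)$ be the conditional expectation of $f(\ph^t\tilde\pi\omega)$ given $\omega^+=\zeta$. Put
$$
f_s(\zeta)=\int_0^{r(\zeta)}e^{st}\bar f(\zeta,t)\,dt,\qquad g_s(\zeta)=\int_0^{r(\zeta)}e^{-st}\tilde g(\zeta,t)\,dt.
$$
Splitting according to the number of returns to the base, we get for small $\re s>0$
$$
\wh{\mathcal C}(s):=\int_0^\infty e^{-st}\mathcal C(t)\,dt=E(s)+\frac1{\int r\,dm}\int g_s\,(1-\cL_s)^{-1}\cL_sf_s\,dm.
$$
Here $E(s)$ is the contribution of the orbits with no return. Decrease $a$ if necessary. By the exponential tails, $E(s)$ and $g_s\in L^1(m)$ are holomorphic for $|\re s|\le a$, and bounded there by $K\|\tilde g\|_\infty$.

If $\zeta,\zeta'$ have the same first letter, then \eqref{e.holder} and \eqref{e.gibbs} give
$$
|\bar f(\zeta,t)-\bar f(\zeta',t)|\le K\theta^{n(\zeta,\zeta')}\|f\|_{C^1}\qquad(0\le t\le r(\zeta)).
$$
So $\cL_sf_s$ has Lipschitz norm at most $K(1+|s|)\|f\|_{C^1}$.

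By Proposition~\ref{p.resolvent}, $\wh{\mathcal C}$ extends to the strip with at most a simple pole at $0$. The residue is the time average of $\mathcal C$, which is zero by ergodicity. Hence, for some integer $N$,
$$
|\wh{\mathcal C}(s)|\le K(1+|s|)^N\|f\|_{C^1}\|\tilde g\|_\infty\qquad(|\re s|\le a).
$$

The $j$-th derivative of $\mathcal C$ is the same correlation with $(-X)^jf$ in place of $f$. Integrating by parts $N+2$ times in the Laplace transform, we obtain
$$
\Big|\wh{\mathcal C}(s)-\frac{\mathcal C(0)}{s+1}\Big|\le\frac K{(1+|s|)^2}\|f\|_{C^{N+3}}\|\tilde g\|_\infty.
$$
Laplace inversion along $\re s=-a$ now gives $|\mathcal C(t)|\le Ke^{-at}\|f\|_{C^{N+3}}\|\tilde g\|_\infty$.

Given $T>0$, take $\tilde g(\zeta,t)=g(\ph^{T+t}p(\zeta))$. By \eqref{e.stable}, it differs from the lift of $g\circ\ph^T$ by at most $Ke^{-\gamma T}\|g\|_{C^1}$. Therefore
$$
\Big|\int f\cdot(g\circ\ph^{2T})\,d\mu\Big|\le K(e^{-aT}+e^{-\gamma T})\|f\|_{C^{N+3}}\|g\|_{C^1}.
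$$
For H\"older $f,g$, apply this to their mollifications at scale $e^{-\eta T}$, with $\eta>0$ small, after subtracting the mean of the first. This proves Theorem~\ref{t.A}, and with it Theorems~\ref{t.surface} and~\ref{t.reeb}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGY} A. Avila, S. Gou\"ezel, J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem{Ba} M. Babillot, \emph{On the mixing property for hyperbolic systems}, Israel J. Math. 129 (2002).

\bibitem{Bu} D. Burguet, \emph{Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy}, Ann. Henri Poincar\'e 25 (2024).

\bibitem{BLT} D. Burguet, G. Liao, Y. Tong, \emph{Entropic continuity of Lyapunov exponents in arbitrary dimension}, arXiv:2611.34165.

\bibitem{BLY} D. Burguet, C. Luo, D. Yang, \emph{Effective SPR property for surface diffeomorphisms and three-dimensional vector fields}, preprint.

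\bibitem{BCL} J. Buzzi, S. Crovisier, Y. Lima, \emph{Symbolic dynamics for large non-uniformly hyperbolic sets of three dimensional flows}, Adv. Math. (2025).

\bibitem{BCS1} J. Buzzi, S. Crovisier, O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022).

\bibitem{BCS2} J. Buzzi, S. Crovisier, O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.

\bibitem{BS} J. Buzzi, O. Sarig, \emph{Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem{Cl} V. Climenhaga, \emph{Specification and towers in shift spaces}, Comm. Math. Phys. 364 (2018).

\bibitem{CKW} V. Climenhaga, G. Knieper, K. War, \emph{Uniqueness of the measure of maximal entropy for geodesic flows on certain manifolds without conjugate points}, Adv. Math. 376 (2021).

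\bibitem{Di} E. I. Dinaburg, \emph{On the relations among various entropy characteristics of dynamical systems}, Math. USSR Izv. 5 (1971).

\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem{DJ} S. Dyatlov, L. Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE 11 (2018).

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem{KB} A. Katok, with K. Burns, \emph{Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems}, Ergodic Theory Dynam. Systems 14 (1994).

\bibitem{Kn} G. Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. 148 (1998).

\bibitem{LLS} F. Ledrappier, Y. Lima, O. Sarig, \emph{Ergodic properties of equilibrium measures for smooth three dimensional flows}, Comment. Math. Helv. 91 (2016).

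\bibitem{LP} J. Li, W. Pan, \emph{Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps}, Invent. Math. 231 (2023).

\bibitem{LMM} Y. Lima, C. Matheus, I. Melbourne, \emph{Polynomial decay of correlations for nonpositively curved surfaces}, Trans. Amer. Math. Soc. (2024).

\bibitem{Li} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. 159 (2004).

\bibitem{LY} C. Luo, D. Yang, \emph{Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms}, arXiv:2602.04275.

\bibitem{MPV} K. Marin, M. Poletti, F. Veiga, \emph{Exponential mixing of measures of maximal entropy for certain skew products}, arXiv preprint (2025).

\bibitem{MU} R. D. Mauldin, M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge University Press, 2003.

\bibitem{Ne} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989).

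\bibitem{Po} M. Pollicott, \emph{On the rate of mixing of Axiom A flows}, Invent. Math. 81 (1985).

\bibitem{St} L. Stoyanov, \emph{Spectral properties of Ruelle transfer operators for regular Gibbs measures and decay of correlations for contact Anosov flows}, Mem. Amer. Math. Soc. (2023).

\bibitem{TZ} M. Tsujii, Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).

\bibitem{Wa} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\bibitem{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem{Yg} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998).

\bibitem{Za} Y. Zang, \emph{Measures of maximal entropy for $C^\infty$ three-dimensional flows}, arXiv preprint (2025).

\end{thebibliography}

\end{document}
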